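\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{dfn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{rmk}{Remark}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sle}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Hydrodynamic limit of activated random walks\\ by duality and comparison of odometers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider activated random walks on the discrete torus, a conservative and non-reversible system with an absorbing-state phase transition. In every dimension and for every sleep rate, we prove that the density converges under diffusive scaling to the unique solution of $\partial_t\rho\in\Delta\Phi(\rho)$. The monotone graph $\Phi$ depends only on the dimension and the sleep rate. It vanishes below a positive threshold, so that the limit is a free boundary problem. The particles are initially active, and their profile is any bounded function. The proof needs no entropy and no knowledge of the invariant measures. A discrete duality estimate bounds the activity from above, and a coupling of odometers bounds it from below.
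\end{abstract}

\section{Introduction and notation}

Conservative particle systems with an absorbing-state phase transition were put forward in \cite{DMVZ} as the mechanism behind self-organized criticality. The one that probabilists have studied most is the system of \emph{activated random walks} (ARW). Particles are either active or asleep. An active particle performs a simple random walk, falls asleep at a constant rate when it is alone on its site, and wakes up any particle that it meets. On $\ZZ^d$ there is a critical density $\rho_c$, below which the system fixates locally and above which activity goes on forever \cite{RS}. This density does not depend on the ergodic law of the initial active particles \cite{RSZ}, and it lies strictly between $0$ and $1$ \cite{ST,AFG}. In dimension one, it is also the density selected by the driven-dissipative version of the model \cite{HJJ}. We refer to \cite{Rolla,LS} for surveys and conjectures.

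These results concern the final fate of the system. Much less is known about its evolution in time. Since only active particles move, the total density $\rho$ and the density $\alpha$ of active particles are linked by a linear conservation law. One expects $\alpha$ to be determined by $\rho$ on the diffusive scale, which gives the closed equation
\begin{equation}\label{eq:pde}
\partial_t\rho=\Delta\alpha,\qquad \alpha\in\Phi(\rho),\qquad \rho(0,\cdot)=\rho_0,
\end{equation}
where $\Phi$ is non-decreasing and vanishes at low density. This closure is the starting point of the hydrodynamic theory of conserved stochastic sandpiles in physics, where it is supported by simulations \cite{CDP,TPD}. To our knowledge it has not been proved for ARW with a finite positive sleep rate, in any dimension or any range of densities.

\subsection{Objectives and state of the art}

The purpose of this work is to derive \eqref{eq:pde}. We know of three families of results close to this question.
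\begin{enumerate}[label=(\roman*)]
\item The entropy methods \cite{GPV,KL,Seth} rely on a known family of invariant measures. Free boundary limits have been obtained for systems with an absorbing phase when the active phase has explicit invariant measures. This is the case for internal diffusion limited aggregation \cite{GQ}, which is close to ARW with infinite sleep rate, and for the facilitated exclusion process \cite{BES}. For ARW, neither a formula nor a uniqueness theorem for the active invariant measures seems to be available.
\item Explicit invariant measures can be dispensed with for some attractive systems, in dimension one and on the Euler scale \cite{BGRS}. The ARW dynamics does not preserve the order of configurations: an active particle leaves its site while a sleeping one stays.
\item Scaling limits of the final odometer are known for internal aggregation \cite{LP} and for the deterministic sandpile \cite{PS}. They are elliptic problems, in which time plays no role. For ARW, a scaling limit of avalanches has been obtained for totally asymmetric walks on $\ZZ$ at the critical density \cite{CR}.
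\end{enumerate}

There is a further obstacle. Every configuration of sleeping particles is stationary, whatever its density in $[0,1]$. Among stationary states, the activity is therefore \emph{not} a function of the density, and \eqref{eq:pde} cannot follow from local stationarity alone.

We take our starting point from Bansaye, Moussa and Mu\~noz-Hern\'andez \cite{BMM}, who derive a cross-diffusion system from random walks without using reversibility or entropy. They regard the gap between the random system and a deterministic one as the solution of a linear equation with a rough random coefficient and a small source. They control this gap by a discrete version of the duality lemma of Pierre and Schmitt \cite{PiSc}, whose constants do not depend on the regularity of the coefficient. In \cite{BMM} the number of particles per site is large, so that the flux is an explicit function of the densities. Here this number is of order one and the flux is unknown.

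What makes the idea applicable is that the duality estimate also handles \emph{inequalities}. We define $\Phi$ from the largest activity that a piece of the system can sustain at a given density. Local averages then satisfy $\alpha\le\Phi(\rho)$ up to an error which is small in $L^2$, and duality carries this one-sided relation to the macroscopic scale. For the opposite inequality, we show that a piece of the system which sustains some activity can be inserted below the odometer of the true system, which it then pushes up. This second step is what rules out dense sleeping regions.

Several other ingredients are borrowed. The stationary local limit of Section~\ref{sec:local} follows \cite{GPV}, and a one-sided replacement lemma appears for condensing zero-range processes in \cite{LoSt}. We subtract a stochastic convolution as in \cite{DD}. Proposition~\ref{prop:stab} is a lattice analogue of the stability of $L^p$-viscosity solutions \cite{CKS}, and test functions were applied to odometers in \cite{PS}. The use of forced topplings to turn one configuration into another comes from \cite{RSZ}, and we control them by a Green function estimate of the kind used in internal aggregation \cite{LBG,LP}.

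Section~\ref{sec:main} defines the process and the graph $\Phi$, and states the results. Section~\ref{sec:first} contains the a priori estimates and the study of local averages. Section~\ref{sec:duality} contains the duality estimates, which give uniqueness and the upper bound on the activity. In Section~\ref{sec:comparison} we prove the lower bound and conclude. A lemma on discrete potentials is left to the appendix.

\subsection{Notation}

\subsubsection*{Lattice functions}
We set $\T_N=(\ZZ/N\ZZ)^d$, $\Lambda_R=\{-R,\dots,R\}^d$ and $\partial\Lambda_R=\Lambda_R\setminus\Lambda_{R-1}$. For a lattice function,
\[
\nabla_jf(x)=f(x+e_j)-f(x),\qquad \Delta f(x)=\sum_{y\sim x}\big(f(y)-f(x)\big),\qquad \Delta_N=N^2\Delta .
\]
The average of $f$ over $\T_N$ is $\av f$, and $\omega_\ell$ is the uniform probability on $\Lambda_\ell$. The kernel of $e^{s\Delta}$ on $\T_N$ is denoted by $k_s$. It satisfies the classical bound
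\begin{equation}\label{eq:heat}
\sum_{x\in\T_N}|\nabla k_s(x)|\le Cs^{-1/2}e^{-cs/N^2}.
\end{equation}

\subsubsection*{Functions of space and time}
We set $\T^d=\RR^d/\ZZ^d$ and $Q_T=[0,T]\times\T^d$. A function on $\T_N$ is seen as a function on $\T^d$ by multilinear interpolation between the points $x/N$. For a random function $f$ on $\RR_+\times\T_N$, we write
\[
\|f\|_q^q=\frac1{N^2}\int_0^{TN^2}\EE\av{|f_t|^q}\,\dd t,\qquad
f^\ell_t=\frac1{\ell^2}\int_t^{t+\ell^2}\omega_\ell*f_s\,\dd s .
\]
The horizon $T$ is arbitrary, so that any estimate may also be used with $T+1$. The constants $c,C$ never depend on $N$, $R$ or $\ell$. The \emph{parabolic boundary} of a cylinder $[t_1,t_2]\times B$ is the union of $\{t_1\}\times B$ and $[t_1,t_2]\times\partial B$.

\section{Main objects and results}\label{sec:main}

\subsection{Activated random walks and scaling}

Fix $d\ge1$ and $\lambda>0$. A configuration is a map $\xi\colon\T_N\to\{0,\sle,1,2,\dots\}$, where $\sle$ stands for one sleeping particle. We write $\eta(x)$ for the number of particles at $x$, and $a(x)$ for the number of active ones. Thus $\sigma=\eta-a$ takes its values in $\{0,1\}$. Each active particle jumps to each neighbour at rate $1$. A lone active particle falls asleep at rate $2d\lambda$, and it wakes up when another particle arrives. This is the usual model with sleep rate $\lambda$, sped up by the factor $2d$.

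We use the site-wise construction \cite{DF,RS}. Let $\gamma=2d(1+\lambda)$. Each site $x$ carries a \emph{stack} $(I_x(k))_{k\ge1}$ of instructions. An instruction is a jump to a given neighbour with probability $1/\gamma$, and it is $\sle$ with the remaining probability. The site also carries Poisson \emph{clocks} of rate $\gamma$, indexed by $j\ge1$. All instructions and clocks are independent. When the $j$-th clock of $x$ rings and $j\le a(x)$, the next instruction at $x$ is read and executed. The instruction $\sle$ has no effect if $\eta(x)\ge2$. Since $\eta(x)$ can only increase between two readings at $x$, we have the following two facts.
\begin{enumerate}[label=(S\arabic*)]
\item If $\eta_t(x)=1$ and the last instruction read at $x$ is $\sle$, then $\xi_t(x)=\sle$.
\item If $\xi_t(x)=\sle$ and $\xi_0(x)\ne\sle$, then an instruction has been read at $x$, and the last one is $\sle$.
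\end{enumerate}

The \emph{odometer} $u_t(x)$ is the number of instructions read at $x$ up to time $t$. Its compensator is $\gamma v_t(x)$, where $v_t=\int_0^ta_s\,\dd s$. The rescaled objects are
\[
\pi^N_t=\frac1{N^d}\sum_{x\in\T_N}\eta_{N^2t}(x)\,\delta_{x/N},\qquad U_N(t)=\frac{v_{N^2t}}{N^2}.
\]

\subsection{The activity function}

Consider an ARW on a torus of side at least $4R$, started from any configuration $\xi$. Sleeping particles are allowed here. For $r,b\ge0$, let $\chi$ solve $\Delta\chi=\eta_0-r$ in $\Lambda_{R-1}$ with $\chi=0$ on $\partial\Lambda_R$, and set
\begin{equation}\label{eq:DR}
D_R(r,b)=\frac1{R^2}\Big(\max_{\Lambda_R}|\chi|+\max_{n\in\{0,\dots,R^2\}}\ \max_{x\in\Lambda_R}|v_n(x)-bn|\Big).
\end{equation}
This quantity is small when, on the scale $R$, the density is $r$ and the activity is $b$.

\begin{dfn}\label{def:phi}
A pair $(r,b)$ is \textsf{admissible} if $0\le b\le r$ and
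\[
\lim_{R\to\infty}\ \inf_\xi\ \EE_\xi\big(D_R(r,b)\wedge1\big)=0,
\]
where the infimum is over all configurations on all tori of side at least $4R$. For $\rho\ge0$ we set
\[
\phi(\rho)=\sup\{b:\ (r,b)\text{ is admissible for some }r\le\rho\},\qquad \Phi(\rho)=[\phi(\rho-),\phi(\rho+)],
\]
with $\phi(0-)=0$. Finally, $\rho^*=\inf\{\rho:\phi(\rho)>0\}$.
\end{dfn}

The pair $(0,0)$ is admissible. Hence $\phi$ is well defined and non-decreasing, and $0\le\phi(\rho)\le\rho$. It depends only on $d$ and $\lambda$.

\begin{dfn}
A \textsf{weak solution} of \eqref{eq:pde} is a pair of non-negative functions $\rho,\alpha\in L^2(Q_T)$ such that $\alpha\in\Phi(\rho)$ almost everywhere and $\rho(t)=\rho_0+\Delta\int_0^t\alpha$ in the sense of distributions, for all $t\le T$.
\end{dfn}

\subsection{Statements}

\begin{thm}\label{thm:main}
Let $d\ge1$, $\lambda>0$, $T>0$, and let $\rho_0\in L^\infty(\T^d)$ be non-negative. Consider ARW on $\T_N$ started from deterministic configurations without sleeping particles. Assume that $\pi_0^N\to\rho_0\,\dd x$ weakly, and that
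\begin{equation}\label{eq:init}
\sup_N\av{\eta_0^p}<\infty\qquad\text{for some }p>d+2 .
\end{equation}
Then \eqref{eq:pde} has a weak solution, its density $\rho$ is unique, and for every continuous function $\varphi$ on $\T^d$,
\[
\sup_{t\le T}\Big|\int\varphi\,\dd\pi_t^N-\int\varphi\,\rho(t)\Big|\longrightarrow0\qquad\text{in probability.}
\]
Moreover $(U_N)$ is tight in $C(Q_T)$. Each of its limit points is almost surely of the form $\int_0^t\alpha$, where $(\rho,\alpha)$ is a weak solution.
\end{thm}

\begin{rmk}
Independent Poisson or Bernoulli data with profile $\rho_0$ satisfy the assumptions almost surely, so they are covered by conditioning. The particles are taken active because a sleeping configuration does not move, whatever its profile.
\end{rmk}

For a constant profile the unique density is constant. This identifies $\phi$ with the order parameter measured in simulations.

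\begin{cor}\label{cor:const}
If $\rho_0$ is a constant $m$ and $\phi$ is continuous at $m$, then $U_N(t,x)\to\phi(m)\,t$ in probability, uniformly on $Q_T$.
\end{cor}

The second result shows that \eqref{eq:pde} has both a frozen phase and a diffusive phase.

\begin{thm}\label{thm:threshold}
We have $\phi(m+)\ge m-1$ for all $m\ge0$, and $0<\rho_c\le\rho^*\le1$.
\end{thm}

Let us say what is not proved here. We expect that $\rho^*=\rho_c$ and that $\phi$ is continuous, but we establish neither. This is why $\Phi$ is treated as a graph, and Theorem~\ref{thm:main} does not depend on these two points. We obtain no rate of convergence. It would also be natural to adapt the method to the stochastic sandpile, which has a similar site-wise construction.

\section{First estimates}\label{sec:first}

From now on the assumptions of Theorem~\ref{thm:main} are in force. We write $m_N=\av{\eta_0}$ and $m=\int\rho_0$, so that $m_N\to m$.

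\subsection{Moments and compactness}

We have $\eta_t=\eta_0+\Delta v_t+M_t$. The martingale $M$ is the compensated sum of the jumps $\delta_y-\delta_x$, which occur at rate $a_t(x)$ for each $y\sim x$. Let
\[
Z_t=\int_0^tk_{t-s}*\dd M_s,\qquad \widetilde v_t=v_t-\int_0^tZ_s\,\dd s .
\]
Since $Z_t=\int_0^t\Delta Z_s\,\dd s+M_t$, we obtain
\begin{equation}\label{eq:vtilde}
\partial_t\widetilde v=a-Z,\qquad \eta_0+\Delta\widetilde v=\eta-Z,\qquad \partial_t\widetilde v-\Delta\widetilde v=\eta_0-\sigma .
\end{equation}

\begin{lem}\label{lem:noise}
Let $q\ge2$ and let $(f_s)_{s\le\tau}$ be deterministic functions on $\T_N$. Set $\kappa(s)=\sum_x\sum_{y\sim x}|f_s(y)-f_s(x)|^2$. If $\int_0^\tau\kappa\le K$ and $|\nabla_j f_s|^2\le K$ for all $j$ and $s$, then
\[
\EE\Big\langle\Big|\int_0^\tau f_{\tau-s}*\dd M_s\Big|^q\Big\rangle\le C_qK^{q/2-1}\int_0^\tau\kappa(\tau-s)\,\EE\av{a_s^{q/2}}\,\dd s .
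\]
\end{lem}

\begin{proof}
By Kunita's inequality \cite{Kun}, the $q$-th moment of a compensated sum of jumps is at most $C_q$ times the sum of two terms. The first is the moment of order $q/2$ of the predictable quadratic variation. At a given site, this variation is the integral of $a$ against a deterministic measure of mass $\int_0^\tau\kappa\le K$, and we apply H\"older's inequality. The second term is the expected sum of the $q$-th powers of the jumps. For it we use $|\nabla_jf|^q\le K^{q/2-1}|\nabla_jf|^2$ and $a\le a^{q/2}$. It remains to average over the site.
\end{proof}

\begin{prop}\label{prop:moments}
For $2\ell<N$, $t\ge0$ and $\tau\ge1$,
\begin{gather}
\|\eta\|_p+\|Z\|_p\le C,\qquad \EE\av{|\omega_\ell*Z_t|^2}\le C\ell^{-d},\label{eq:mom}\\
\EE\av{|\nabla(v_{t+\tau}-v_t)|^p}\le C\tau^{p/2}\Big(1+\EE\av{\eta_t^p}+\frac1\tau\int_t^{t+\tau}\EE\av{\eta_s^p}\,\dd s\Big).\label{eq:grad}
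\end{gather}
\end{prop}

\begin{proof}
A self-adjoint Markov generator has maximal $L^p$ regularity \cite{Lam}: the solution of $\partial_tw-\Delta w=f$, $w_0=0$, satisfies $\|\Delta w\|_{L^p}\le C_p\|f\|_{L^p}$ in space and time. The constant does not depend on $N$, as one sees by applying this result to the disjoint union of all the tori. By \eqref{eq:vtilde} and \eqref{eq:init}, we get $\|\eta-Z\|_p\le C$.

For $f_s=k_s*\omega$ we have $\kappa(s)=-\frac{\dd}{\dd s}\sum_xf_s(x)^2$, so that $\int_0^\infty\kappa\le\sum_x\omega(x)^2$. With $\omega=\omega_\ell$ and $q=2$, Lemma~\ref{lem:noise} gives the second bound in \eqref{eq:mom}, because $\av{a_s}\le m_N$. With $\omega=\delta_0$ and $q=p$, it gives $\|Z\|_p^p\le C\|\eta\|_p^{p/2}$ after integration in time. Hence $\|\eta\|_p\le C+C\|\eta\|_p^{1/2}$. As $\|\eta\|_p$ is finite, the first bound follows.

The identities \eqref{eq:vtilde} hold for any initial configuration, so by the Markov property we may take $t=0$ in \eqref{eq:grad}. Duhamel's formula and \eqref{eq:heat} give the pathwise bound
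\begin{equation}\label{eq:gradtilde}
\av{|\nabla\widetilde v_\tau|^p}\le C\tau^{p/2}\big(1+\av{\eta_0^p}\big).
\end{equation}
Next, $v_\tau-\widetilde v_\tau=\int_0^\tau g_{\tau-s}*\dd M_s$ with $g_s=\int_0^sk_{s'}\,\dd s'$. For $f_s=\nabla_jg_s$, Parseval's identity gives $\kappa(s)\le2\sum_x|\Delta g_s|^2=2\sum_x|k_s-k_0|^2\le2$. We conclude by Lemma~\ref{lem:noise} with $K=2\tau$.
\end{proof}

Let $\widetilde U_N(t)=N^{-2}\widetilde v_{N^2t}$. Let $\Theta_N$ and $\Theta$ be the solutions with zero mean of $\Delta_N\Theta_N=\eta_0-m_N$ and $\Delta\Theta=\rho_0-m$. By Lemma~\ref{lem:pot} of the appendix, $\Theta_N\to\Theta$ uniformly.

\begin{prop}\label{prop:tight}
The sequence $(\widetilde U_N)$ is tight in $C(Q_T)$, and $\sup_{Q_T}|U_N-\widetilde U_N|\to0$ in probability. Let $U$ be a limit point in law, and set
\[
V=\Theta+U,\qquad \alpha=\partial_tV,\qquad \rho=m+\Delta V=\rho_0+\Delta U .
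\]
Then almost surely $\rho,\alpha\in L^p(Q_T)$ and $(\rho-1)_+\le\alpha\le\rho$.
\end{prop}

\begin{proof}
By \eqref{eq:gradtilde}, \eqref{eq:vtilde} and \eqref{eq:mom}, $\widetilde U_N$ is bounded in probability in $L^\infty(0,T;W^{1,p})$ and in $W^{1,p}(0,T;L^p)$. Since $p>d$, Morrey's inequality and the Arzel\`a--Ascoli theorem give tightness.

Fix $t$. By \eqref{eq:grad} and \eqref{eq:gradtilde}, $U_N(t)-\widetilde U_N(t)$ is bounded in probability in $W^{1,p}$. By \eqref{eq:mom}, its convolution with $\omega_\ell$ tends to $0$ in $L^2$ when $\ell=\lfloor\eps N\rfloor$, for every small $\eps>0$. So it tends to $0$ uniformly, in probability. The convergence is also uniform in $t$, because $U_N$ is non-decreasing in time and $(\widetilde U_N)$ is tight.

The bounds \eqref{eq:mom} and the identities \eqref{eq:vtilde} pass to the limit. They give $\rho,\alpha\in L^p$ and $0\le\rho-\alpha\le1$. Finally $\alpha\ge0$ by monotonicity.
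\end{proof}

By the Calder\'on--Zygmund inequality, $\nabla^2V\in L^p$ as well. A function with $\partial_tV,\nabla^2V\in L^p$ and $p>(d+2)/2$ is twice parabolically differentiable almost everywhere \cite[Appendix]{CKS}. That is, at almost every $(t_0,x_0)$,
\begin{equation}\label{eq:taylor}
V(t,x)=\Pi(x)+\alpha(t_0,x_0)(t-t_0)+o\big(|x-x_0|^2+|t-t_0|\big),
\end{equation}
where $\Pi$ is a polynomial of degree at most two and $m+\Delta\Pi=\rho(t_0,x_0)$. Our task is to prove that $\alpha\in\Phi(\rho)$ almost everywhere.

\subsection{Local averages}\label{sec:local}

\begin{prop}\label{prop:local}
Every sequence $N\to\infty$ has a subsequence along which the following holds. For every Lipschitz function $F\colon\RR\to\RR$ such that $F\ge\phi$ on $\RR_+$,
\[
\lim_{\ell\to\infty}\ \limsup_{N\to\infty}\ \big\|\big(a^\ell-F(\eta^\ell)\big)_+\big\|_2=0 .
\]
\end{prop}

\begin{proof}
\emph{Step 1: a stationary field.} Choose $(t,x)$ uniformly in $[0,TN^2]\times\T_N$, independently of the process. For $(n,y)\in\ZZ\times\ZZ^d$, set
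\[
\eta(n,y)=\eta_{t+n}(x+y),\qquad (\bar\eta,\bar a)(n,y)=\int_n^{n+1}(\eta_{t+s},a_{t+s})(x+y)\,\dd s,
\]
where the process is extended by $0$ to negative times. By \eqref{eq:mom}, these variables have bounded $p$-th moments. Along a subsequence, the finite-dimensional laws converge to those of a field which is stationary under the shifts of $\ZZ^{d+1}$. We denote it by the same letters. By Fatou's lemma it has finite $p$-th moments, and by \eqref{eq:grad} it satisfies
\begin{equation}\label{eq:gradlim}
\EE\Big|\nabla\sum_{0\le n<\tau}\bar a(n,0)\Big|^p\le C\tau^{p/2}\qquad\text{for all integers }\tau\ge1 .
\end{equation}
Let $(\varrho,\beta)$ be the conditional expectation of $(\bar\eta,\bar a)(0,0)$ given the shift-invariant events. We have $0\le\beta\le\varrho$. By the mean ergodic theorem, the average of $(\bar\eta,\bar a)$ over a box converges in $L^2$ to $(\varrho,\beta)$ when all the sides of the box tend to infinity, wherever the box is located.

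The expected number of jumps across the boundary of a cube of side $\ell$ during a time $\tau$, averaged over the position of the cube, is at most $C\tau\ell^{d-1}$. Hence the average of $\eta(0,\cdot)$ over the cube, and the average of $\bar\eta$ over this cube and the times $0\le n<\tau$, differ by at most $C\tau/\ell$ in $L^1$. Taking $1\ll\tau\ll\ell$, we see that the averages of $\eta(0,\cdot)$ over large cubes also converge to $\varrho$.

\emph{Step 2: $D_R(\varrho,\beta)\to0$ in probability.} Formula \eqref{eq:DR} makes sense for the limit field, with $\eta_0=\eta(0,\cdot)$ and $v_n=\sum_{0\le n'<n}\bar a(n',\cdot)$. Rescale $\Lambda_R$ to the cube $[-1,1]^d$. The function $\eta(0,\cdot)-\varrho$ is bounded in probability in $L^p$. By Step 1, its average over any fixed subcube tends to $0$ in probability. Lemma~\ref{lem:pot} then shows that $R^{-2}\max|\chi|\to0$ in probability.

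Fix $s\in(0,1]$. By Step 1, the average of $R^{-2}v_{\lfloor sR^2\rfloor}$ over any fixed subcube tends to $\beta s$. By \eqref{eq:gradlim} and Morrey's inequality, the H\"older seminorm of this function is bounded in probability. So it converges to $\beta s$ uniformly on the cube. Since $v_n$ is non-decreasing in $n$, the convergence is also uniform in $s$.

\emph{Step 3: $(\varrho,\beta)$ is almost surely admissible.} Let $(r,b)$ belong to the support of its law, and let $\eps>0$. Take a continuous function $\Psi\colon\RR^2\to[0,1]$ which equals $1$ at $(r,b)$ and vanishes outside the ball of radius $\eps$ around this point. Let $W_R$ be the value of $\Psi$ at the average of $(\bar\eta,\bar a)$ over $\{-R^2,\dots,-1\}\times\Lambda_R$. Then $W_R\to\Psi(\varrho,\beta)$ in probability, and $\EE\Psi(\varrho,\beta)>0$. By the maximum principle,
\[
D_R(r,b)\le D_R(\varrho,\beta)+|\varrho-r|+|\beta-b| .
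\]
With Step 2 we deduce that, for all large $R$,
\[
\EE\big(W_R\,(D_R(r,b)\wedge1)\big)<3\eps\,\EE W_R .
\]
Both sides are expectations of bounded continuous functions of finitely many coordinates. The same inequality thus holds on $\T_N$, for some $N\ge4R$. There, $W_R$ depends only on the process before time $t$. By the Markov property, $\EE_\xi(D_R(r,b)\wedge1)<3\eps$ for some configuration $\xi$. As $\eps$ is arbitrary, $(r,b)$ is admissible.

We conclude that $\beta\le\phi(\varrho)\le F(\varrho)$ almost surely. For fixed $\ell$, the squared norm in the statement converges to $T$ times the corresponding second moment of the limit field, by uniform integrability ($p>2$). This moment tends to $\EE(\beta-F(\varrho))_+^2=0$ as $\ell\to\infty$.
\end{proof}

\section{Duality estimates}\label{sec:duality}

\subsection{The continuous setting}

\begin{lem}\label{lem:unique}
Two weak solutions of \eqref{eq:pde} with the same initial datum have the same density.
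\end{lem}

\begin{proof}
Let $z=\rho-\rho'$ and $f=\alpha-\alpha'$. The Fourier coefficients satisfy $\frac{\dd}{\dd t}\widehat z_k=-4\pi^2|k|^2\widehat f_k$ and vanish at time $0$. In particular $\widehat z_0=0$. For $k\ne0$, multiply by the conjugate of $\widehat z_k/(4\pi^2|k|^2)$, integrate in time and sum over $k$. Since $z,f\in L^2(Q_T)$, we get
\[
\frac12\sum_{k\ne0}\frac{|\widehat z_k(t)|^2}{4\pi^2|k|^2}+\int_{Q_t}zf=0 .
\]
The graph $\Phi$ is monotone, so $zf\ge0$. Therefore $z=0$.
\end{proof}

\subsection{The discrete duality lemma}

In this subsection time is macroscopic, and $|f|_2^2=\int_0^T\av{f^2}\,\dd t$. The estimate \eqref{eq:dual} below is the discrete duality estimate of \cite{BMM} without source term, in any dimension. We combine it with the positivity of the dual solution.

\begin{lem}\label{lem:dual}
Let $\mu$ be a measurable function on $[0,T]\times\T_N$ with values in $[c,1/c]$. Let $w$ be absolutely continuous in time, with $w(0)=0$ and $\partial_tw\le\mu\Delta_Nw+f$ almost everywhere. Then
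\[
\av{w(t_0)}\le c^{-1}\sqrt T\,|f|_2\qquad\text{for all }t_0\le T .
\]
\end{lem}

\begin{proof}
Let $z$ solve $-\partial_tz=\Delta_N(\mu z)$ on $[0,t_0]$, with $z(t_0)=1$. In reversed time this is the forward equation of a Markov chain. Thus $z\ge0$ and $\av z=1$. Let $\psi$ be the solution with zero mean of $-\Delta_N\psi=z-1$. We have
\[
\frac12\frac{\dd}{\dd t}\av{\psi(z-1)}=\av{\psi\,\partial_tz}=\av{(z-1)\mu z}.
\]
The quantity $\av{\psi(z-1)}$ is non-negative and vanishes at time $t_0$. Hence $\int_0^{t_0}\av{\mu z^2}\le\int_0^{t_0}\av{\mu z}$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:dual}
\int_0^{t_0}\av{\mu z^2}\,\dd t\le\int_0^{t_0}\av\mu\,\dd t .
\end{equation}
In particular $\int_0^{t_0}\av{z^2}\le T/c^2$. Since $z\ge0$, we also have $\frac{\dd}{\dd t}\av{zw}\le\av{zf}$. We conclude by integrating in time.
\end{proof}

The next proposition is deterministic. It says that a one-sided nonlinear relation survives a limit in which the derivatives converge only weakly.

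\begin{prop}\label{prop:stab}
Let $F\colon\RR\to\RR$ be Lipschitz with $c\le F'\le1/c$. Let $V_N$ be functions on $[0,T]\times\T_N$, absolutely continuous in time, which converge uniformly to $V\in C(Q_T)$. Assume that
\[
f_N:=\big(\partial_tV_N-F(m_N+\Delta_NV_N)\big)_+\qquad\text{satisfies}\qquad|f_N|_2\to0 .
\]
If $V$ has an expansion \eqref{eq:taylor} at a point $(t_0,x_0)$ with $t_0>0$, then $\alpha(t_0,x_0)\le F(m+\Delta\Pi)$.
\end{prop}

\begin{proof}
Assume the contrary. Near $(t_0,x_0)$, define
\[
\psi(t,x)=\Pi(x)+\alpha(t_0,x_0)(t-t_0)+\delta\big(|x-x_0|^2+t_0-t\big).
\]
For small $\delta>0$ we have $\partial_t\psi>F(m+\Delta\psi)$. Glue $\psi$ to a large constant away from the point. We obtain a smooth function on $Q_{t_0}$ such that $V-\psi$ vanishes at $(t_0,x_0)$ and is negative elsewhere. Let $O$ be a small neighbourhood of $(t_0,x_0)$ in $Q_{t_0}$, disjoint from $\{t=0\}$, in which $\psi$ is given by the formula above. Choose $\delta'>0$ such that $V-\psi\le-2\delta'$ outside $O$.

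Set $w_N=V_N-\psi+\delta'$. For large $N$, we have $w_N<0$ outside $O$, and $\partial_t\psi\ge F(m_N+\Delta_N\psi)$ in $O$. On the set $\{w_N>0\}$, therefore,
\[
\partial_tw_N\le F(m_N+\Delta_NV_N)-F(m_N+\Delta_N\psi)+f_N=\mu\Delta_Nw_N+f_N ,
\]
where $\mu$ is a difference quotient of $F$ and lies in $[c,1/c]$. On this set $\Delta_Nw_N\le\Delta_N(w_N)_+$. On its complement we put $\mu=1$. There $\partial_t(w_N)_+=0$ almost everywhere, and $\Delta_N(w_N)_+\ge0$. So Lemma~\ref{lem:dual} applies to $(w_N)_+$ on $[0,t_0]$, and $\av{(w_N)_+(t_0)}\to0$. This is absurd, because $w_N(t_0)$ converges uniformly to a continuous function which equals $\delta'$ at $x_0$.
\end{proof}

\subsection{Upper bound on the activity}

\begin{prop}\label{prop:upper}
For every limit point $U$, almost surely, $\alpha\le\phi(\rho+)$ almost everywhere.
\end{prop}

\begin{proof}
We work along a subsequence for which $U_N\to U$ in law and Proposition~\ref{prop:local} holds. Fix rational numbers $r\ge0$ and $b>\phi(r+)$. Since $\phi(s)\le s$, the function
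\[
F(s)=b+c^{-1}(s-r)_+-c\,(r-s)_+
\]
is larger than $\phi$ on $\RR_+$ if $c>0$ is small enough. Choose $\ell=\ell_N\to\infty$ so slowly that $\ell/N\to0$ and $\|(a^\ell-F(\eta^\ell))_+\|_2\to0$. Set
\[
V_N(t)=\omega_\ell*\Theta_N+N^{-2}\,\widetilde v^{\,\ell}_{N^2t}.
\]
By Proposition~\ref{prop:tight}, $V_N\to V$ in law in $C(Q_T)$. By \eqref{eq:vtilde},
\[
\partial_tV_N=a^\ell-Z^\ell,\qquad m_N+\Delta_NV_N=\eta^\ell-Z^\ell ,
\]
where the right-hand sides are taken at time $N^2t$. Since $\|Z^\ell\|_2\to0$ by \eqref{eq:mom}, the error $f_N$ of Proposition~\ref{prop:stab} satisfies $\EE|f_N|_2^2\to0$. By Skorokhod's representation theorem, we may assume that $V_N\to V$ and $|f_N|_2\to0$ almost surely. Proposition~\ref{prop:stab} then gives $\alpha\le F(\rho)$ almost everywhere. In particular $\alpha\le b$ almost everywhere on $\{\rho\le r\}$. The result follows by letting $r$ and $b$ vary.
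\end{proof}

\section{Comparison of odometers and proof of the theorems}\label{sec:comparison}

\subsection{Prescribing a configuration}

We work in $\Lambda_R$ with one family of stacks. Let $n_{x\to y}(k)$ be the number of jumps towards $y$ among $I_x(1),\dots,I_x(k)$. For $w\colon\Lambda_R\to\NN$ and $x\in\Lambda_{R-1}$, set
\[
\mathcal Lw(x)=\sum_{y\sim x}\Big(n_{y\to x}\big(w(y)\big)-n_{x\to y}\big(w(x)\big)\Big).
\]
This is the net number of particles received by $x$ when $w(y)$ instructions are executed at each site $y$. Raising $w(x)$ by one lowers $\mathcal Lw(x)$ by at most one. Raising $w(y)$ with $y\ne x$ does not lower $\mathcal Lw(x)$.

We call a random function $w$ a \emph{stopping surface} if the shifted stacks $(I_x(w(x)+k))_{k\ge1}$, $x\in\Lambda_R$, have the same joint law as the original ones.

\begin{lem}\label{lem:surface}
Let $K\ge1$ and let $R$ be large. Let $\zeta\colon\Lambda_{R-1}\to\NN$ and $h\colon\Lambda_R\to[R^2,KR^2]$ be deterministic, with $\Delta h=\zeta$ in $\Lambda_{R-1}$. There is a stopping surface $w$ such that, outside an event of probability at most $CR^de^{-c\sqrt R}$,
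\[
\mathcal Lw=\zeta\ \text{ in }\Lambda_{R-1},\qquad |w/\gamma-h|\le2R^{7/4}\ \text{ in }\Lambda_R .
\]
The constants depend only on $d$, $\lambda$ and $K$.
\end{lem}

\begin{proof}
On $\partial\Lambda_R$ we take $w=\lfloor\gamma h\rfloor$. In $\Lambda_{R-1}$, call $\lfloor\gamma h\rfloor-R^2$ the floor and $\lfloor\gamma h\rfloor+R^2$ the ceiling. Start with $w$ equal to the floor. As long as some site $x$ is below the ceiling and satisfies $\mathcal Lw(x)>\zeta(x)$, raise $w(x)$ by one at the first such site, for some fixed order. The procedure stops. Each decision depends only on instructions already read, and none is read beyond $w$. So $w$ is a stopping surface. At the end,
\begin{equation}\label{eq:obstacle}
\mathcal Lw(x)\le\zeta(x)\ \text{ if $x$ is below the ceiling},\qquad \mathcal Lw(x)\ge\zeta(x)\ \text{ if $x$ is above the floor}.
\end{equation}
The second inequality holds just after the last increase of $w(x)$, and later steps preserve it.

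Let $G$ be the Green function of $-\Delta$ in $\Lambda_{R-1}$, extended by $0$. Set $Y=G(\mathcal L w-\gamma^{-1}\Delta w)$. Then
\[
Y(x)=\sum_{z\in\Lambda_R}\ \sum_{k=1}^{w(z)}\ \sum_{y\sim z}\Big(\mathbf 1_{\{I_z(k)\text{ is a jump to }y\}}-\frac1\gamma\Big)\big(G(x,y)-G(x,z)\big).
\]
In the order in which the instructions are read, this sum is a martingale. An instruction at $z$ contributes at most $2c_z$ in absolute value, where $c_z=\max_{y\sim z}|G(x,y)-G(x,z)|$. The Dirichlet energy of $G(x,\cdot)$ equals $G(x,x)$. It is at least $G(x,x)^2/R$, as one sees along a straight path from $x$ to the boundary. Hence $\sum_zc_z^2\le2G(x,x)\le2R$. At most $CR^2$ instructions are read at each site, so the squares of the bounds on the increments add up to at most $CR^3$. By Azuma's inequality and a union bound, $\max|Y|\le R^{7/4}$ outside an event of the stated probability. We assume this from now on.

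The function $X=w/\gamma-h-Y$ satisfies $\Delta X=\mathcal Lw-\zeta$ in $\Lambda_{R-1}$, and $|X|\le1$ on $\partial\Lambda_R$. Where $X>1$, the function $w$ is above the floor, so $\Delta X\ge0$ by \eqref{eq:obstacle}. Where $X<-1$, it is below the ceiling, so $\Delta X\le0$. The maximum principle gives $|X|\le1$ everywhere, which proves the bound on $w$. In turn this bound shows that $w$ lies strictly between the floor and the ceiling. By \eqref{eq:obstacle}, $\mathcal Lw=\zeta$.
\end{proof}

\subsection{The coupling}

\begin{prop}\label{prop:coupling}
Let $\xi_0$ and $\xi_0'$ be configurations on two tori which contain $\Lambda_R$, and assume that $\xi_0$ has no sleeping particle. Let $h,h'\colon\Lambda_R\to[-KR^2,KR^2]$ satisfy $\Delta h=\eta_0$ and $\Delta h'=\eta_0'$ in $\Lambda_{R-1}$. Let $0\le t_1<t_2$. One can couple the ARW $\xi$ started from $\xi_0$ at time $0$ with the ARW $\xi'$ started from $\xi_0'$ at time $t_1$, in such a way that
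\[
\Gamma=(h+u/\gamma)-(h'+u'/\gamma)
\]
has the following property outside an event of probability at most $CR^de^{-c\sqrt R}$. If $\Gamma>4R^{7/4}$ on the parabolic boundary of $[t_1,t_2]\times\Lambda_R$, then $\Gamma\ge-4R^{7/4}$ in the whole cylinder.

The same holds when $\xi$ is the ARW in $\Lambda_{R-1}$ with particles killed on $\partial\Lambda_R$, where we then set $u=0$.
\end{prop}

\begin{proof}
After adding the same constant to $h$ and $h'$, we apply Lemma~\ref{lem:surface} twice to the same family of stacks. This gives stopping surfaces $w$ and $w'$, associated with $(\eta_0,h)$ and $(\eta_0',h')$. In $\Lambda_R$, let $\xi$ read the stacks above $w$, and let $\xi'$ read the stacks above $w'$. In $\Lambda_R$ the two processes use the same clocks, independent of the stacks. Outside $\Lambda_R$ they use independent stacks and clocks. Each process then has the required law.

Assume that the conclusion of Lemma~\ref{lem:surface} holds for both surfaces. Then
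\begin{equation}\label{eq:balance}
\eta_t=\mathcal L(w+u_t),\qquad\eta'_t=\mathcal L(w'+u'_t)\qquad\text{in }\Lambda_{R-1}.
\end{equation}
If $\Gamma>4R^{7/4}$ on the parabolic boundary, then $w'+u'<w+u$ there. It suffices to show that $w'+u'\le w+u$ in the cylinder.

Suppose that this fails, and consider the first time at which it does. Almost surely a single clock rings at that time. It belongs to a site $x\in\Lambda_{R-1}$, and it triggers a reading for $\xi'$ but not for $\xi$. Just before that time we thus have
\[
w'+u'\le w+u\ \text{ in }\Lambda_R,\qquad (w'+u')(x)=(w+u)(x),\qquad a'(x)>a(x).
\]
By \eqref{eq:balance}, $\eta'(x)\le\eta(x)$. The only possibility is that $\xi(x)=\sle$ and $\xi'(x)=1$. By (S2), the instruction of index $(w+u)(x)$ at $x$ is $\sle$. Now $w'(x)<w(x)+u_{t_1}(x)$, so $u'(x)\ge1$, and this same instruction is the last one read by $\xi'$ at $x$. By (S1), $\xi'(x)=\sle$, a contradiction.
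\end{proof}

When we apply this proposition, we may replace $u/\gamma$ by $v$. Indeed $u(x)-\gamma v(x)$ is a martingale with unit jumps and bracket $\gamma v(x)$. By Freedman's inequality, for every $K$,
\begin{equation}\label{eq:freedman}
\PP\Big(\exists\,t\ge0,\ x\in\Lambda_R:\ |u_t(x)-\gamma v_t(x)|\ge R^{3/2}\ \text{ and }\ v_t(x)\le KR^2\Big)\le CR^de^{-cR}.
\end{equation}

\subsection{Lower bound on the activity}

\begin{prop}\label{prop:lower}
For every limit point $U$, almost surely, $\alpha\ge\phi(\rho-)$ almost everywhere.
\end{prop}

\begin{proof}
\emph{Step 1: comparison with polynomials.} A \emph{test} consists of
\begin{itemize}
\item an admissible pair $(r,b)$;
\item a cylinder $\mathcal C=[t_1,t_2]\times(x_0+[-L,L]^d)\subset Q_T$, with $L<1/4$ and $0<t_2-t_1\le L^2$;
\item a polynomial $P$ of degree at most two, with $m+\Delta P=r$.
\end{itemize}
We say that $V$ \emph{fails} the test if $V-P-bt$ is positive on the parabolic boundary of $\mathcal C$ and negative somewhere in $\mathcal C$. Let us show that this has probability zero for a fixed test.

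Let $R=\lceil LN\rceil$ and $x_N=\lfloor Nx_0\rfloor$, and identify $x_N+\Lambda_R\subset\T_N$ with $\Lambda_R$. By admissibility, there are configurations $\xi_0'$, depending on $R$, for which $D_R(r,b)\to0$ in probability. Let $\chi$ be the corresponding function in \eqref{eq:DR}. It is deterministic, and $\max|\chi|=o(R^2)$. For $y\in\Lambda_R$, set
\begin{align*}
h(y)&=N^2\Theta_N(x_N+y)+\frac{m_N}{2d}|y|^2,\\
h'(y)&=N^2P\Big(\frac{x_N+y}N\Big)+N^2bt_1+\frac m{2d}|y|^2+\chi(y).
\end{align*}
The lattice Laplacian is exact on quadratic polynomials. So $\Delta h=\eta_0$ and $\Delta h'=\eta_0'$ in $\Lambda_{R-1}$, and both functions are $O(R^2)$. Apply Proposition~\ref{prop:coupling} on the time interval $[N^2t_1,N^2t_2]$, whose length is at most $R^2$. By \eqref{eq:freedman}, the tightness of $(U_N)$ and the choice of $\xi_0'$,
\[
N^{-2}\,\Gamma(N^2t,y)-\big(\Theta_N+U_N-P-bt\big)\Big(t,\frac{x_N+y}N\Big)\longrightarrow0
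\]
uniformly on the cylinder, in probability. Failing the test is an open condition on $V\in C(Q_T)$. By Proposition~\ref{prop:coupling} and the portmanteau theorem, it has probability zero.

For a given continuous $V$, failure is also an open condition on the parameters of the test. These form a separable metric space. Hence, almost surely, $V$ fails no test.

\emph{Step 2: conclusion.} Suppose that \eqref{eq:taylor} holds at a point $(t_0,x_0)$ with $t_0>0$, and that $\alpha<\phi(\rho-)$ at this point. There is then an admissible pair $(r,b)$ with $r<\rho$ and $b>\alpha$. Let $\delta=(\rho-r)/(2d)$ and $\delta'=\min(\delta,b-\alpha)$. For small $L$, take $t_1=t_0-L^2$, $t_2=t_0$ and
\[
P(x)=\Pi(x)-\delta|x-x_0|^2-bt_0+\tfrac12\delta'L^2 .
\]
Then $m+\Delta P=r$, and on $\mathcal C$,
\[
V-P-bt=\delta|x-x_0|^2+(b-\alpha)(t_0-t)-\tfrac12\delta'L^2+o(L^2).
\]
For small $L$ this function is positive on the parabolic boundary, and it is negative at $(t_0,x_0)$. So $V$ fails a test, which Step 1 excludes.
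\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:tight}, $(U_N)$ is tight. By Propositions~\ref{prop:upper} and~\ref{prop:lower}, for every limit point $U$ the pair $(\rho_0+\Delta U,\partial_tU)$ is almost surely a weak solution of \eqref{eq:pde}. In particular a weak solution exists. By Lemma~\ref{lem:unique}, $\rho_0+\Delta U$ is the deterministic density $\rho$. For smooth $\varphi$,
\[
\int\varphi\,\dd\pi_t^N=\int\varphi\,\dd\pi_0^N+\av{U_N(t)\,\Delta_N\varphi}+\av{\varphi\,M_{N^2t}} .
\]
The last term is a martingale whose bracket is $O(N^{-d})$, so it vanishes uniformly by Doob's inequality. Along any subsequence for which $U_N$ converges in law, the other terms converge to $\int\varphi\,\rho(t)$, uniformly in $t$. This proves the convergence for smooth $\varphi$. It extends to continuous $\varphi$ because the mass is bounded.
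\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:const}]
The constant pair $(m,\phi(m))$ is a weak solution, so $\rho=m$. Since $\Phi(m)=\{\phi(m)\}$, the only limit point of $U_N$ is $\phi(m)\,t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Take bounded initial configurations with constant profile $m$. For any limit point we have $\rho=m$, so Propositions~\ref{prop:tight} and~\ref{prop:upper} give $m-1\le\alpha\le\phi(m+)$. It follows that $\rho^*\le1$. The positivity of $\rho_c$ is proved in \cite{ST}.

To prove that $\rho_c\le\rho^*$, we use the following criterion from \cite{RS}. Start from independent Poisson numbers of active particles with mean $r'<\rho_c$. Then the total number of instructions read at the origin, for the ARW in $\Lambda_{R-1}$ with killing on $\partial\Lambda_R$, is tight as $R\to\infty$.

Let $(r,b)$ be admissible with $b>0$, let $r'>r$, and condition on such a Poisson configuration. By the law of large numbers and Lemma~\ref{lem:pot}, almost surely there are functions $h$ with $\Delta h=\eta_0$ in $\Lambda_{R-1}$ and $h(y)=r'|y|^2/(2d)+o(R^2)$. Fix $0<\delta<\min\{b/2,(r'-r)/(2d)\}$. Take $\xi_0'$ and $\chi$ as in the proof of Proposition~\ref{prop:lower}, and set
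\[
h'(y)=\frac r{2d}|y|^2+\chi(y)-\delta R^2,\qquad t_1=0,\qquad t_2=\frac{2\delta}bR^2 .
\]
Uniformly on $[0,t_2]\times\Lambda_R$ and in probability,
\[
\Gamma(t,y)=\frac{u_t(y)}\gamma+\frac{r'-r}{2d}|y|^2+\delta R^2-bt+o(R^2).
\]
With probability tending to one, this is larger than $cR^2$ on the parabolic boundary. Proposition~\ref{prop:coupling}, used at the point $(t_2,0)$, gives $u_{t_2}(0)\ge(\gamma\delta-o(1))R^2$. By the criterion, $r'\ge\rho_c$. Hence $r\ge\rho_c$, and $\phi$ vanishes on $[0,\rho_c)$.
\end{proof}

\section{Appendix}

\subsection{Discrete potentials}

\begin{lem}\label{lem:pot}
Let $p>d$.
\begin{enumerate}[label=(\roman*)]
\item Let $f_N\colon\T_N\to\RR$ be bounded in $L^p(\T^d)$ and converge weakly to $f$. Then the solution with zero mean of $\Delta_N\Theta_N=f_N-\av{f_N}$ converges uniformly to the solution with zero mean of $\Delta\Theta=f-\int f$.
\item Let $f_R\colon\Lambda_R\to\RR$ be such that $f_R(R\,\cdot)$ is bounded in $L^p([-1,1]^d)$ and converges weakly to $0$. Then the solution of $\Delta\chi=f_R$ in $\Lambda_{R-1}$ with $\chi=0$ on $\partial\Lambda_R$ satisfies $\max|\chi|=o(R^2)$.
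\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $\Theta_N=-N^{-2}\int_0^\infty k_s*(f_N-\av{f_N})\,\dd s$. By \eqref{eq:heat}, $\av{|N\nabla\Theta_N|^p}\le C$. By Morrey's inequality the sequence is relatively compact in $C(\T^d)$, and the Fourier coefficients identify its limit.

(ii) Extend $f_R$ by $0$ to $\T_N$ with $N=4R$, and apply (i). The function $N^2\Theta_N(y)+\av{f_R}|y|^2/(2d)$ has Laplacian $f_R$ in $\Lambda_{R-1}$, and it is $o(R^2)$ on $\Lambda_R$. We conclude by the maximum principle.
\end{proof}

\end{document}
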